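# Integral and real filling volumes are comparable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the least mass of an integral current with a given boundary in $\mathbb R^N$ is at most a dimensional constant times the least mass of a real current with that boundary. This holds in every dimension and codimension. It settles a problem arising from an example of L. C. Young (1963) and left open by R. Young. It follows that the real and integral flat norms are equivalent on integral flat chains. For coefficients in $(\mathbb Z^k,\ell^\infty)$ the constant is also independent of $k$.

## 1. Introduction

All currents have compact support, and $\mathbf M$ denotes mass. Let $T$ be the boundary of an integer rectifiable $m$-current in $\mathbb R^N$, $m\ge1$. Define
$$\mathrm{FV}_{\mathbb Z}(T)=\inf\{\mathbf M(R):R\text{ integer rectifiable},\ \partial R=T\},$$
and define $\mathrm{FV}_{\mathbb R}(T)$ in the same way using all real currents. The first quantity is the value of the oriented Plateau problem. The second is the value of its convex relaxation, whose dual is the method of calibrations. Clearly $\mathrm{FV}_{\mathbb R}\le \mathrm{FV}_{\mathbb Z}$. The question is whether the ratio is bounded.

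### Previous results

Federer [F2] proved that the two quantities agree for $m=1$ and $m=N-1$, and that in general $\mathrm{FV}_{\mathbb R}(T)=\lim_{\nu\to\infty}\mathrm{FV}_{\mathbb Z}(\nu T)/\nu$. Examples of L. C. Young [LY], Morgan [M] and White [W1] show that equality fails for curves in $\mathbb R^4$. Almgren studied the resulting questions about multiples of a boundary; see [W2].

The strongest general result is due to R. Young [RY]. He proved that $\mathrm{FV}_{\mathbb Z}(T)\le C(N,\nu)\,\mathrm{FV}_{\mathbb Z}(\nu T)$ for each fixed $\nu$, by lifting cycles mod $\nu$ to integral cycles with mass ratio at most $C(N,\nu)$. He lists three problems as open [RY, §1]: the behaviour of the constant for large $\nu$, the boundedness of $\mathrm{FV}_{\mathbb Z}/\mathrm{FV}_{\mathbb R}$, and the relation between the real and integral flat norms.

For vector coefficients there is a gap even in codimension one. There Canevari and Le [CL] bounded the ratio for $(\mathbb Z^k,\ell^p)$ by $\min\{k,\,2k^{1-1/p}-1\}$, using BV liftings of torus-valued maps.

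### New results

**Theorem A.** For every $N$ there is $C_N$ such that, for every $T$ as above,
$$\mathrm{FV}_{\mathbb Z}(T)\le C_N\,\mathrm{FV}_{\mathbb R}(T).$$

For an integral flat chain $S$, let $\mathcal F(S)$ be the infimum of $\mathbf M(A)+\mathbf M(B)$ over decompositions $S=A+\partial B$ with $A,B$ integer rectifiable. Let $\mathbf F(S)$ be the same infimum over real currents.

**Corollary B.** With constants depending only on $N$:

1. $\mathrm{FV}_{\mathbb Z}(\nu T)\ge C_N^{-1}\,\nu\,\mathrm{FV}_{\mathbb Z}(T)$ for every integer $\nu\ge1$.
2. $\mathbf F(S)\le\mathcal F(S)\le C_N\mathbf F(S)$ for every integral flat chain $S$ in $\mathbb R^N$.

More generally, let $\Lambda$ be a full-rank lattice in a finite-dimensional normed space $E$. Call $\Lambda$ *$\kappa$-round* if
$$\sup_{z\in E}\operatorname{dist}(z,\Lambda)\le\kappa\min_{0\ne\lambda\in\Lambda}|\lambda|.$$
Define $\mathrm{FV}_\Lambda$ using rectifiable currents with multiplicities in $\Lambda$, and $\mathrm{FV}_E$ using all $E$-valued currents. Mass is dual to comass, as in [MM, CL].

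**Theorem C.** If $\Lambda$ is $\kappa$-round and $T$ bounds a rectifiable $\Lambda$-current in $\mathbb R^N$, then $\mathrm{FV}_\Lambda(T)\le C(N,\kappa)\,\mathrm{FV}_E(T)$. The constant does not depend on $\dim E$. Consequently, for the $\ell^p$ norm and in every codimension,
$$\mathrm{FV}_{\mathbb Z^k}(T)\le C_N\,k^{\min\{1/p,\;1-1/p\}}\,\mathrm{FV}_{\mathbb R^k}(T).\tag{1}$$

For $p=\infty$ this replaces the factor $k$ of [CL] by a constant. Unlike the constants in [CL], ours depend on $N$ and are not explicit.

These results follow from a lifting theorem. A *cellular* chain in $\mathbb R^N$ is a finite combination of faces of the unit cubical grid.

**Theorem D.** Let $\Lambda$ be $\kappa$-round and let $\nu\ge1$ be an integer. Put $\Gamma=\nu^{-1}\Lambda$, give $G=\Gamma/\Lambda$ the quotient norm, and let $q:\Gamma\to G$ be the quotient map. For every cellular $m$-cycle $A$ in $\mathbb R^N$ with coefficients in $G$, $m\ge1$, there is a cellular $\Gamma$-cycle $\tilde A$ with
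$$q\tilde A=A,\qquad \mathbf M(\tilde A)\le C(N,\kappa)\,\mathbf M(A).$$

For $\Lambda=\mathbb Z$ this is [RY, Theorem 1.2] with a constant independent of $\nu$. We do not use that theorem.

### The method

We put $A$ on a horosphere in hyperbolic space and fill it with an area-minimizing $G$-chain $W$. The part of $W$ at height $h$ is a regularization of $A$ at scale $h$. Lifting $W$ cell by cell could cost $\mathbf M(A)$ at every scale, so we divide it into three parts.

- Where $W$ has small density, there is a canonical lift, at no cost (§3).
- The region where $W$ is not flat has bounded cost, summed over all scales. This follows from a two-point first variation identity (§4).
- The remainder lies near a smooth, almost vertical manifold (§5). There we transport lifts downward along a flow (§6).

The division into flat and non-flat scales follows the strategy of [RY], which rests on the work of Jones and David–Semmes on uniform rectifiability. Our argument needs no lower density bound uniform in $\nu$. Minimal fillings in hyperbolic space go back to Anderson [An]. Lemma 4 uses Allard's tilt-excess argument [Al]. Section 6 is related to the $\varepsilon$-approximation of Varopoulos and Garnett, and to the averaging over cuts in [DI].

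## 2. Conventions

Sections 2–7 prove Theorem D. There are no nonzero $N$-cycles, so assume $1\le m\le N-1$. Put
$$n=m+1,\qquad d=N+1>n,\qquad a=\mathbf M(A).$$
Constants $C,c>0$ depend only on $N$ and $\kappa$.

Rescale the norm so that $\sup_z\operatorname{dist}(z,\Lambda)=1$. We use only the following properties of the coefficients.

- The group $G$ is finite, and each $g\in G$ has a lift $\tilde g\in\Gamma$ with $|\tilde g|=|g|\le1$.
- If $z\in\Gamma$ and $|z|\le1/(2\kappa)$, then $|qz|=|z|$.

A *chain* is a compactly supported rectifiable chain over $G$ or $\Gamma$. A $j$-chain $X$ with multiplicity $\theta$ has Euclidean mass measure $\|X\|=|\theta|\mathcal H^j$. We use the standard theory [Fl, W3, W4, DH]: Lipschitz push-forward, the homotopy formula, slicing and coarea, and the constancy theorem. For these discrete groups, flat chains of finite mass are rectifiable. Over $G$, chains in a fixed compact set with bounded mass and boundary mass form a flat-compact set.

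We also use White's deformation theorem [W3], whose constants do not depend on the group. For $t>0$, it writes a chain $X$ with $\mathbf M(\partial X)<\infty$ as
$$X=L+R+\partial B,\qquad \mathbf M(R)\le Ct\,\mathbf M(\partial X).\tag{2}$$
Here $L$ is cellular in a grid of mesh $t$, and $L,R$ are supported within distance $Ct$ of $\operatorname{spt}X$.

Let $\mathbb H=\mathbb R^N\times(0,\infty)$, with points $x=(x',h(x))$, and let $e=(0,1)$. We regard $A$ as a chain in $\{h=1\}$. Let $\rho$ be the distance of the hyperbolic metric $h^{-2}|dx|^2$. Open hyperbolic balls are written $\mathcal B_R(x)$ and Euclidean balls $B(x,r)$. All other metric notions are Euclidean unless stated otherwise. A *vertical plane* is an $n$-dimensional linear subspace containing $e$.

The *Whitney cubes* are the closed dyadic cubes $Q$ of side $\ell(Q)=2^j$ that tile $\mathbb R^N\times[2^j,2^{j+1}]$, for $j\ge0$. An $n$-chain $Y$ is *$\varepsilon$-light* if
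$$\|Y\|(Q)\le\varepsilon\,\ell(Q)^n\quad\text{for every Whitney cube }Q.$$
A $j$-chain is *thin* if its support is $\mathcal H^{j+1}$-null. Thinness is preserved by sums, restrictions, Lipschitz images and Lipschitz homotopies.

## 3. A rounding lemma

**Lemma 1.** There is $\varepsilon_0(N,\kappa)>0$ with the following property. Suppose that
$$A=qZ+\partial(Y_1+Y_2),$$
where $Z$ is an $m$-cycle over $\Gamma$ and $Y_1,Y_2$ are $n$-chains over $G$, all thin and supported in $\{h\ge1\}$. If $Y_1$ is $\varepsilon_0$-light, then there is a cellular $\Gamma$-cycle $\tilde A$ with $q\tilde A=A$ and
$$\mathbf M(\tilde A)\le C\Big(a+\mathbf M(Z)+\int h^{-1}\,d\|Y_2\|\Big).$$

*Proof.* The faces of the Whitney cubes form a cell complex, if on each hyperplane $h=2^j$, $j\ge1$, we use the finer of the two tilings. Each cell meets boundedly many others, and incident cells of positive dimension have comparable sizes. We apply the Federer–Fleming construction simultaneously to $Y=Y_1+Y_2$ and $Z$.

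Proceed through $j=d,d-1,\dots,n$, with the current chains supported in the $j$-skeleton. In each $j$-cell $\sigma$, choose a point $z$ in the concentric cube of half the size. Require that $z\notin\operatorname{spt}Z$ and, if $j>n$, that $z\notin\operatorname{spt}Y$. By thinness this excludes a null set. Map a tiny homothetic copy of $\sigma$ about $z$ onto $\sigma$ by dilation, and project the rest of $\sigma$ radially to $\partial\sigma$. These maps define a Lipschitz map of the skeleton that fixes $A$.

The radial projection has derivative at most $C\ell(\sigma)/|x-z|$. For $i<j$, the $i$-th power of this quantity has bounded average in $z$. So, on average, the mass of the part of $Z$ in the interior of $\sigma$ grows by a bounded factor. The same holds for $Y$ when $j>n$.

When $j=n$, the multiplicity $\theta$ of $Y$ is constant near $z$, because $z\notin\operatorname{spt}\partial Y$. The image of $Y$ then has constant multiplicity $\theta(z)$ on $\sigma$, so the same average bound holds. At every stage, choose $z$ satisfying the bounds for both chains.

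We obtain a cellular chain $Y'$ and, by the constancy theorem, a cellular cycle $Z'$ in the Whitney complex. They satisfy
$$\partial Y'=A-qZ',\qquad \mathbf M(Z')\le C\,\mathbf M(Z).$$
Each closed cell was mapped into itself. Hence the coefficient of $Y'$ on an $n$-cell $\sigma$ satisfies
$$|Y'(\sigma)|\le C\sum_{Q\supset\sigma}\ell(Q)^{-n}\|Y\|(Q).\tag{3}$$

Lift each coefficient of $Y'$ to an element of $\Gamma$ of the same norm, obtaining $\tilde Y$. All coefficients of $\partial\tilde Y$ have norm at most $C$. Call $Q$ *heavy* if $\|Y_2\|(Q)>\varepsilon_0\ell(Q)^n$.

If an $m$-cell $\tau$ lies in no heavy cube, (3) gives $|\partial\tilde Y(\tau)|\le C\varepsilon_0$. Choose $\varepsilon_0$ so that this is at most $1/(2\kappa)$. Then $|\partial\tilde Y(\tau)|=|\partial Y'(\tau)|$. Therefore
$$\mathbf M(\partial\tilde Y)\le\mathbf M(\partial Y')+C\sum_{Q\text{ heavy}}\ell(Q)^m\le a+C\,\mathbf M(Z)+\frac C{\varepsilon_0}\int h^{-1}d\|Y_2\|.$$
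The cycle $Z'+\partial\tilde Y$ reduces to $A$. Let $\tilde A$ be its vertical projection to $\{h=1\}$. This projection is cellular in the unit grid and has no larger mass. ∎

## 4. The hyperbolic filling

Choose a $G$-chain $W$ in $\mathbb H$ with $\partial W=A$ that minimizes the hyperbolic mass $\int h^{-n}d\|W\|$.

Such a chain exists. The closed hyperbolic convex hull of $\operatorname{spt}A$ is compact and lies in the horoball $\{h\ge1\}$. Nearest-point retraction onto it does not increase hyperbolic mass. Compactness and lower semicontinuity thus give a minimizer supported in this hull. Put $\mu=\|W\|$.

Compare $W$ with the cylinder $A\times[1,t]$, capped at height $t$ by a fixed filling of $A$. Letting $t\to\infty$ gives
$$\int h^{-n}d\mu\le a,\qquad\text{and hence}\qquad \mu\{h\le t\}\le t^na\quad(t\ge1).\tag{4}$$

Let $\Pi_x$ be the orthogonal projection onto the normal space of $W$ at $x$. When the point is understood, write $v^\perp=\Pi_xv$ and $v^\top=v-v^\perp$. Let $\operatorname{div}_W$ be the tangential divergence. The first variation of hyperbolic mass along the field $h^n\xi$ gives
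$$\int\operatorname{div}_W\xi\,d\mu=n\int\frac{e^\perp\cdot\xi}{h}\,d\mu\tag{5}$$
for every smooth field $\xi$ vanishing near $\operatorname{spt}A$.

Thus $W$ has locally bounded mean curvature off $\operatorname{spt}A$. Since $G$ is finite, the monotonicity formula [S, §17] shows that $\operatorname{spt}W$ has locally finite $\mathcal H^n$ measure there. In particular $W$ is thin. We use this fact only qualitatively.

**Lemma 2 (upper density).** If $h(x)\ge2$ and $r\le h(x)/8$, then $\mu(B(x,r))\le Cr^n$.

*Proof.* The ball $B(x,3r)$ misses $\operatorname{spt}A$, and $h^{-n}$ varies on it by a bounded factor. Rescale so that $r=1$, and put $f(s)=\mu(B(x,s))$. For almost every $s\in(1,2)$, the chain $X=W\llcorner B(x,s)$ has $\mathbf M(\partial X)\le f'(s)$.

Apply (2) with $t\le c$, and replace $X$ by $L+R$. Every coefficient of $L$ has norm at most $1$, so $\mathbf M(L)\le Ct^{n-d}$. Minimality gives
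$$f(s)\le C_0\big(t^{n-d}+tf'(s)\big).$$
If $f(1)$ exceeds a suitable constant, we may take $t=(2C_0/f(s))^{1/(d-n)}$. This gives $f'\ge cf^{1+1/(d-n)}$ almost everywhere on $(1,2)$. The nondecreasing function $-f^{-1/(d-n)}$ then has derivative at least $c$. Integration gives $f(1)^{-1/(d-n)}\ge c$, so $f(1)\le C$. ∎

The next lemma is the central estimate.

**Lemma 3 (square function).** We have
$$\int_{h\ge3}\frac{|e^\perp|^2}{h}\,d\mu\le Ca\tag{6}$$
and
$$\iint_{\substack{h(x),\,h(y)\ge3\\ \rho(x,y)\le60}}\frac{|\Pi_x(y-x)|^2}{h(x)^{n+3}}\,d\mu(y)\,d\mu(x)\le Ca.\tag{7}$$

*Proof.* Let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(0,2]$ and $1$ on $[3,\infty)$. Put $\bar\mu=\zeta(h)\mu$. Taking $\xi=\zeta(h)e$ in (5) and using (4) gives
$$n\int\frac{|e^\perp|^2}{h}\,d\bar\mu=\int\zeta'(h)|e^\top|^2d\mu\le Ca.\tag{8}$$
This proves (6).

For $x=(x',h)$ and $y=(y',l)$, define
$$u=(x'-y',0),\qquad v=u+2he,\qquad \Delta^2=|u|^2+h^2+l^2,$$
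$$\alpha=2d+n+1,\qquad K(x,y)=(hl)^d\Delta^{-\alpha}.$$
The kernel $K$ is symmetric.

We first need an integral bound. Cover $\{l\ge2\}$ with bounded overlap by balls $B(y,h(y)/8)$ centred in that set. For fixed $x$, the function $K\Delta^2$ is comparable to a constant on each ball. Lemma 2 and $l\le\Delta$ give
$$\int K\frac{\Delta^2}{h^2}\,d\bar\mu(y)\le C\int_{\mathbb H}K\frac{\Delta^2}{h^2}\,l^{n-d}\,dy\le Ch^{d-2}\int_{\mathbb H}\Delta^{1-2d}\,dy=\frac Ch.\tag{9}$$

Now fix $y$, and take all derivatives and projections at $x$. We have
$$\operatorname{div}_Wv=n+1-|e^\perp|^2,\qquad \nabla K=K\Big(\frac dh\,e-\alpha\frac{u+he}{\Delta^2}\Big).$$
In particular,
$$(n+1)K+\nabla K\cdot v=\alpha K\,\frac{l^2-h^2}{\Delta^2}.$$
Since $(\nabla K)^\top\cdot v=\nabla K\cdot v-(\nabla K)^\perp\cdot v^\perp$, we obtain
$$\operatorname{div}_W(Kv)-\frac nhK\,e^\perp\cdot v=\alpha K\,\frac{l^2-h^2}{\Delta^2}+KJ,\tag{10}$$
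where
$$J=\Big(\alpha\frac{u^\perp+he^\perp}{\Delta^2}-\frac{d+n}{h}\,e^\perp\Big)\cdot(u^\perp+2he^\perp)-|e^\perp|^2.$$
Because $h\le\Delta$ and $\alpha\ge2$,
$$J\ge\alpha\frac{|u^\perp|^2}{\Delta^2}-C\frac{|u^\perp||e^\perp|}{h}-C|e^\perp|^2\ge\frac{|u^\perp|^2}{\Delta^2}-C\frac{\Delta^2}{h^2}|e^\perp|^2.\tag{11}$$

Apply (5) to $\xi=\zeta(h)Kv$ and integrate against $d\bar\mu(y)$. The first term on the right of (10) is antisymmetric in $x$ and $y$, so its double integral vanishes. What remains is
$$\iint KJ\,d\bar\mu\,d\bar\mu=-\iint\zeta'(h)K\,e^\top\!\cdot v\;d\bar\mu(y)\,d\mu(x).$$
Where $\zeta'\ne0$ we have $2\le h\le3$ and $|v|\le C\Delta^2/h^2$. By (9) and (4), the right side is at most $Ca$. Now (11), (9) and (8) give
$$\iint K\frac{|u^\perp|^2}{\Delta^2}\,d\bar\mu\,d\bar\mu\le Ca.$$

On the domain of (7), we have $K\Delta^{-2}\ge ch^{-n-3}$ and $|\Pi_x(y-x)|\le|u^\perp|+Ch|e^\perp|$. The last display, Lemma 2 and (6) prove (7). ∎

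We next define functions that measure density and flatness. Put $h_0=3^{60}$, so that $\mathcal B_{55}(x)\subset\{h>3\}$ whenever $h(x)\ge h_0$. Fix two smooth cutoffs with values in $[0,1]$:

- a radial function $\phi$, equal to $1$ on $B(0,1/16)$ and supported in $B(0,1/8)$;
- a function $\psi$, equal to $1$ on $[0,50]$ and $0$ on $[51,\infty)$.

For $h=h(x)\ge h_0$, set
$$\Theta(x)=h^{-n}\int\phi\Big(\frac{y-x}{h}\Big)\,d\mu(y),$$
$$\beta(x)=\min_{P\text{ vertical}}\ h^{-n-2}\int\psi(\rho(x,y))\operatorname{dist}(y,x+P)^2\,d\mu(y).$$

**Lemma 4.** The function $\beta$ is locally Lipschitz, with $|\nabla\beta|\le C/h$. Moreover,
$$\int_{h\ge h_0}\frac\beta h\,d\mu\le Ca,\qquad \int_{h\ge h_0}|(\nabla\Theta)^\top|\,d\mu\le Ca.\tag{12}$$

*Proof.* For each fixed $P$, Lemma 2 bounds the gradient of the expression defining $\beta$ by $C/h$. This bound passes to the minimum.

The tangent plane of $W$ at $x$ is within $C|\Pi_xe|$ of a vertical plane. Hence
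$$\beta(x)\le C|\Pi_xe|^2+Ch^{-n-2}\int_{\mathcal B_{51}(x)}|\Pi_x(y-x)|^2\,d\mu(y).$$
The first inequality in (12) follows from Lemma 3.

For the second, fix $x$ and a unit vector $\tau$ tangent to $W$ at $x$. Put
$$\phi_x(y)=\phi\Big(\frac{y-x}h\Big),\qquad w(y)=\tau+(\tau\cdot e)\frac{y-x}{h}.$$
Then $\operatorname{div}_Ww=n(\tau\cdot e)/h$. Differentiating $\Theta$ and applying (5) to $\phi_xw$ gives
$$\partial_\tau\Theta(x)=-h^{-n}\int\big(\nabla\phi_x\cdot w+\phi_x\operatorname{div}_Ww\big)\,d\mu=-h^{-n}\int\Big(\Pi_y\nabla\phi_x+\frac{n\phi_x}{h(y)}\Pi_ye\Big)\cdot\Pi_yw\,d\mu(y).$$
Since $\phi$ is radial, $|\Pi_y\nabla\phi_x|\le Ch^{-2}|\Pi_y(y-x)|$. Also $|\Pi_yw|\le|\Pi_y-\Pi_x|+|\Pi_y(y-x)|/h$, where matrices carry the Hilbert–Schmidt norm. Thus
$$|(\nabla\Theta)^\top(x)|\le\frac C{h^{n+1}}\int_{B(x,h/8)}\Big(|\Pi_ye|^2+\frac{|\Pi_y(y-x)|^2}{h^2}+|\Pi_y-\Pi_x|^2\Big)d\mu(y).\tag{13}$$

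To bound the last term, take a cutoff $\omega$ equal to $1$ on $B(x,h/8)$ and supported in $B(x,h/4)$, with $0\le\omega\le1$ and $|\nabla\omega|\le C/h$. Apply (5) to $\xi(y)=\omega(y)^2\Pi_x(y-x)$. We have
$$\operatorname{div}_W\big(\Pi_x(y-x)\big)=\tfrac12|\Pi_y-\Pi_x|^2,\qquad (I-\Pi_y)\Pi_x=(\Pi_x-\Pi_y)\Pi_x.$$
It follows that
$$\int\omega^2|\Pi_y-\Pi_x|^2d\mu(y)\le\frac Ch\int\omega\,\big(|\Pi_y-\Pi_x|+|\Pi_ye|\big)\,|\Pi_x(y-x)|\,d\mu(y).$$
After absorbing the first term,
$$\int_{B(x,h/8)}|\Pi_y-\Pi_x|^2d\mu(y)\le C\int_{B(x,h/4)}\Big(|\Pi_ye|^2+\frac{|\Pi_x(y-x)|^2}{h^2}\Big)d\mu(y).$$

Insert this in (13) and integrate in $x$. The heights $h(x)$ and $h(y)$ are comparable. The terms containing $y-x$ are therefore bounded by (7), exchanging $x$ and $y$ where needed. The terms containing $\Pi_ye$ are bounded by Fubini's theorem, Lemma 2 and (6). ∎

## 5. An approximating manifold

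For $x\in\mathbb H$, the map $\Phi_x(y)=(y-(x',0))/h(x)$ is a Euclidean similarity and a hyperbolic isometry. It sends $x$ to $e$.

Call a set $\Sigma$ *$\eta$-flat at $x$* if there is a vertical plane $P$ such that $\Phi_x(\Sigma)$ coincides in $\mathcal B_{20}(e)$ with the graph of a smooth map $P\to P^\perp$ of $C^2$ norm at most $\eta$.

**Lemma 5.** Given $\varepsilon,\eta>0$, there is $\delta=\delta(N,\kappa,\varepsilon,\eta)>0$ with the following property. Put
$$F_0=\{x\in\operatorname{spt}W:\ h(x)\ge h_0,\ \Theta(x)\ge\varepsilon,\ \beta(x)\le\delta\}.$$
There are a smooth embedded $n$-manifold $\Sigma\subset\{h>1\}$ and a locally $2$-Lipschitz map $p$ from a neighbourhood of $F_0$ to $\Sigma$ such that, for each $x\in F_0$, we have $|p(x)-x|\le h(x)/10$ and $\Sigma$ is $\eta$-flat at $p(x)$.

*Proof.* Fix a smooth $\chi\ge0$, equal to $1$ on $[0,23]$ and $0$ on $[24,\infty)$. For $\rho(z,F_0)\le22$, consider the probability measure proportional to $\chi(\rho(z,\cdot))\mu$. Let $b(z)$ be its barycentre. Let $\mathsf N(z)$ be the spectral projection for the $d-n$ smallest eigenvalues of its covariance matrix. We show below that $\mathsf N$ is well defined. Set
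$$\Sigma=\{z:\ \rho(z,F_0)<21,\ \ \mathsf N(z)(z-b(z))=0\}.$$

Fix $x\in F_0$. Normalize by $\Phi_x$, replacing $\mu$ by $h(x)^{-n}\Phi_{x\#}\mu$. The construction commutes with this normalization. Let $P$ attain the minimum in $\beta(x)$, and let $\Pi_P$ be the projection onto $P^\perp$.

We claim that for small $\delta$ the projection $\mathsf N$ is well defined and smooth on $\overline{\mathcal B}_{22}(e)$, and that
$$\mathsf N(z)\to\Pi_P,\qquad \mathsf N(z)(z-b(z))\to\Pi_Pz\qquad\text{in }C^2(\overline{\mathcal B}_{22}(e))\tag{14}$$
as $\delta\to0$, uniformly in $x$ and $\mu$.

Otherwise, take a sequence of counterexamples with $\delta\to0$. By Lemma 2, after passing to a subsequence, the planes converge to a vertical plane $P$ and the measures converge weakly in $\mathcal B_{50}(e)$ to a measure $\mu_\infty$. This measure is supported in $P$ and has mass at least $\varepsilon$ in $\overline B(e,1/8)$. It inherits the growth bound of Lemma 2, so it vanishes on affine subspaces of dimension $n-1$.

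For each $z\in\overline{\mathcal B}_{22}(e)$, the weight $\chi(\rho(z,\cdot))$ equals $1$ on $\overline B(e,1/8)$. So the limiting barycentre lies in $P$, and the limiting covariance has kernel exactly $P^\perp$. The weights are smooth and supported in $\overline{\mathcal B}_{46}(e)$. Hence barycentres and covariances converge with all derivatives in $z$. There is therefore a uniform spectral gap, and (14) holds along the subsequence. This contradiction proves the claim.

For small $\delta$, the projection $\Pi_P$ is injective on the range of $\mathsf N(z)$. Thus in $\mathcal B_{21}(e)$ the set $\Sigma$ is the zero set of the $P^\perp$-valued map $\Pi_P\mathsf N(z)(z-b(z))$. Using a fixed cutoff, extend this map from $\mathcal B_{21}(e)$ to a map on $\mathbb R^d$ that is $C^2$-close to $\Pi_P$. By the implicit function theorem, $\Sigma$ agrees in $\mathcal B_{21}(e)$ with an entire graph over $P$ whose $C^2$ norm tends to zero with $\delta$.

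Let $p$ be Euclidean nearest-point projection to $\Sigma$. On $B(e,1/10)$ it agrees with nearest-point projection to that graph. For small $\delta$ it is well defined and $2$-Lipschitz there, and $p(e)$ is as close to $e$ as we wish. Renormalizing at $p(e)$ gives $\eta$-flatness. ∎

## 6. Lifting on an almost vertical manifold

**Lemma 6.** There is $\eta=\eta(N)>0$ with the following property. Let $\Sigma\subset\{h>1\}$ be a smooth embedded $n$-manifold that is $\eta$-flat at every point of a compact set $F\subset\Sigma$. Let $X$ be an $n$-chain over $G$, supported in $F$, with $\mathbf M(\partial X)<\infty$. For every $\varepsilon\in(0,1)$ there is a decomposition
$$X=q\tilde X+X_1+X_2$$
into chains supported in $\Sigma$, where $\tilde X$ has coefficients in $\Gamma$, such that $\partial\tilde X$ is thin, $X_1$ is $C\varepsilon$-light, and
$$\mathbf M(\partial\tilde X)+\int h^{-1}d\|X_2\|\le\frac C\varepsilon\,\mathbf M(\partial X).$$

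*Proof.* The manifold need not be orientable. Multiplicities are taken relative to a local orientation, and change sign with it. We compare multiplicities at the two ends of a path by transporting the orientation along the path. Let $\theta$ be the multiplicity of $X$.

Write $\Omega_R=\{z\in\Sigma:\rho(z,F)<R\}$. For $R\le19$ this set has compact closure in $\Sigma$. On $\Omega_{19}$ define $V=e^\top/|e^\top|^2$, where $\top$ now refers to $\Sigma$. Then
$$V\cdot e=1,\qquad |V-e|\le C\eta,\qquad |DV|\le C\eta/h.\tag{15}$$
We call the integral curves of $V$ *rays*, and the hyperplanes $h=2^j$ *levels*. For small $\eta$, a ray has hyperbolic length less than $1$ between consecutive levels.

**Step 1: a forest of discs.** On each level $h=r$, choose a maximal $r/10$-separated subset of $\Omega_{10}\cap\{h=r\}$. Enumerate all the chosen points as $z_i$; there are finitely many. Put $r_i=h(z_i)$ and
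$$D_i=\{z\in\Sigma:\ h(z)=r_i,\ |z-z_i|<r_i\}\subset\mathcal B_1(z_i).$$
These are smooth, almost round $m$-discs. They cover the points of $\Omega_{10}$ that lie on levels.

Suppose $z_i\in\Omega_9$. The ray from $z_i$ reaches height $2r_i$ within distance $r_i/5$ of some $z_j$ on that level. Choose one such $j$ and call it the *parent* of $i$. Since $r_i+C\eta r_i+r_i/5<2r_i$, (15) shows:
$$\text{every ray through }D_i\text{ passes through the disc of the parent of }i.\tag{16}$$
Other indices have no parent.

**Step 2: approximate multiplicities.** Orient $\Sigma\cap\mathcal B_6(z_i)$ as a graph. Choose a constant $\theta_i\in G$ minimizing $\int_{\Sigma\cap\mathcal B_5(z_i)}|\theta-\theta_i|\,d\mathcal H^n$. Since $\theta=0$ off $F$,
$$\theta_i\ne0\quad\Longrightarrow\quad z_i\in\Omega_5\ \text{ and }\ D_i\subset\Omega_6.\tag{17}$$

We have the Poincaré inequality
$$\int_{\Sigma\cap\mathcal B_5(z_i)}|\theta-\theta_i|\,d\mathcal H^n\le Cr_i\,\|\partial X\|(\mathcal B_6(z_i)).\tag{18}$$
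To see that the constant is independent of $G$, pass to graph coordinates. Take an $n$-ball $U$ whose graph contains $\Sigma\cap\mathcal B_5(z_i)$ and lies in $\mathcal B_6(z_i)$. In these coordinates, the homotopy formula for translation by $v$ gives
$$\int_{U\cap(U+v)}|\theta(y-v)-\theta(y)|\,dy\le|v|\,\|\partial X\|(U).$$
Integrating over $|v|\le\operatorname{diam}U$ bounds $\iint_{U\times U}|\theta(y)-\theta(z)|$, and choosing a suitable $z$ gives (18).

Put $b_i=C_1r_i^{-m}\|\partial X\|(\mathcal B_9(z_i))$. The points $z_i$ are uniformly separated in the hyperbolic metric, so
$$\sum_i b_ir_i^m\le C\,\mathbf M(\partial X).\tag{19}$$
If $\rho(z_i,z_j)\le3$, then (18) for both $i$ and $j$ applies on $\Sigma\cap\mathcal B_2(z_i)$. This set is connected and has area at least $cr_i^n$. Thus, for a sufficiently large constant $C_1$, and comparing orientations in this set,
$$|\theta_i-\theta_j|\le b_i\qquad\text{whenever }\rho(z_i,z_j)\le3.\tag{20}$$

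**Step 3: marking discs.** Let $c_i$ be the sum of $b_j$ over $i$ and all its ancestors. Given $t\in[0,\varepsilon)$, *mark* $i$ and $D_i$ if the interval $(c_i-b_i,c_i]$ meets $t+\varepsilon\mathbb Z$. For uniformly random $t$ this has probability at most $b_i/\varepsilon$. By (19) we can fix $t$ so that
$$\sum_{i\text{ marked}}r_i^m\le\frac C\varepsilon\,\mathbf M(\partial X).\tag{21}$$
Along a string of consecutive unmarked ancestors, the intervals are adjacent and avoid $t+\varepsilon\mathbb Z$. So the sum of the $b_i$ along such a string is less than $\varepsilon$. We deduce the following.

> **(∗)** Suppose a ray segment in $\Omega_8$ runs upward from $D_i$ to $D_j$, with $r_i<r_j$, and meets no marked disc except possibly at its upper endpoint. Then $|\theta_i-\theta_j|<\varepsilon$, with orientations compared along the segment.

Indeed, each disc met by the segment has its centre in $\Omega_9$, and so has a parent. By (16), the segment meets the discs of the successive ancestors $i=i_0,i_1,\dots,i_s$, where $r_{i_s}=r_j/2$. These are all unmarked. Consecutive centres in the list $i_0,\dots,i_s,j$ are at hyperbolic distance less than $3$. Hence (20) gives $|\theta_i-\theta_j|\le b_{i_0}+\dots+b_{i_s}<\varepsilon$.

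**Step 4: the lift.** For marked $j$, let $D_j'$ be $D_j$ minus all marked discs of smaller index. Call $j$ *active* if it is marked and $|\theta_j|\ge\varepsilon$. For active $j$, follow the ray downward from each point of $D_j'$ until it next meets a marked disc. Let $U_j$ be the union of these arcs, without their endpoints.

These arcs stay in $\Omega_7$ and do terminate. By (17), an arc starts in $\Omega_6$. If it is in $\Omega_6$ at one level, it stays in $\Omega_7$ down to the next level, where it meets some $D_i$. If it does not stop there, (∗) gives $\theta_i\ne0$, so by (17) it is again in $\Omega_6$. Only finitely many levels meet $\Omega_7$, so the arc stops.

The sets $U_j$ are disjoint, because $j$ is determined by the first point of a marked disc on the upward ray. The flow transports the orientation near $D_j$ to a neighbourhood of $\overline{U_j}$. Using this orientation, define
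$$\tilde X=\sum_{j\text{ active}}\tilde\theta_j\,[\![U_j]\!],\qquad q\tilde\theta_j=\theta_j,\quad|\tilde\theta_j|\le1.$$

For marked $i$, let $S_i$ consist of $\overline{D_i}$ and the downward rays from $\partial D_i\cap\Omega_8$, continued as long as they stay in $\Omega_8$. By (15), the flow from height $r_i$ to height $s<r_i$ stretches tangent vectors by at most $(r_i/s)^{C\eta}$. For small $\eta$ this gives
$$\mathcal H^m(S_i)\le Cr_i^m+Cr_i^{m-1}\int_0^{r_i}(r_i/s)^{C\eta(m-1)}\,ds\le Cr_i^m.\tag{22}$$

We claim that the boundary of $U_j$ in $\Sigma$ lies in $S=\bigcup_{i\text{ marked}}S_i$. Let $x\in\overline{U_j}\setminus S$. By continuity of the flow, the ray from $x$ up to height $r_j$ exists and lies in $\overline{\Omega_7}\subset\Omega_8$. Since $x\notin S$, this segment does not start on a closed marked disc and meets the boundary of no marked disc. So the corresponding segments from all nearby points meet exactly the same marked discs. Some of these points belong to $U_j$, and hence all of them do. Thus $x$ is interior to $U_j$, proving the claim.

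It follows that each $U_j$ has finite perimeter and that $\partial\tilde X$ is thin. A set has density $1/2$ on its reduced boundary, so a point lies on the reduced boundaries of at most two of the disjoint sets $U_j$. By (21) and (22),
$$\mathbf M(\partial\tilde X)\le2\,\mathcal H^m(S)\le\frac C\varepsilon\,\mathbf M(\partial X).$$

**Step 5: the error.** Let $f$ be the multiplicity of $q\tilde X$. Both $f$ and $\theta$ vanish outside $F\cup\bigcup_jU_j$. Take a point $x$ of this set that is not on a level, and let $x^+$ be the first point on a level along its upward ray. We claim that there is an index $i$ with
$$x^+\in D_i,\qquad |f(x)-\theta_i|<2\varepsilon.\tag{23}$$

Suppose first that $x\in U_j$. If $x^+\in D_j$, take $i=j$. Otherwise take any $D_i$ containing $x^+$ and apply (∗).

Now suppose that $x\in F\setminus\bigcup_jU_j$, so that $f(x)=0$. Follow the ray upward to the first point $y$ that lies in a marked disc or in a disc $D_j$ with $\theta_j=0$. By (17), the ray stays in $\Omega_7$ until this happens, so $y$ exists. If $y\in D_j'$ for a marked $j$, then $j$ is not active, since $x\notin U_j$. In either case $y$ lies in a disc $D_j$ with $|\theta_j|<\varepsilon$. If $y=x^+$, take $i=j$. Otherwise take any $D_i$ containing $x^+$ and apply (∗). This proves (23).

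Let $X_1$ be the restriction of $X-q\tilde X$ to $\{|\theta-f|\le4\varepsilon\}$, and let $X_2$ be the remainder. By flatness, $\mathcal H^n(\Omega_8\cap Q)\le C\ell(Q)^n$ for every Whitney cube. So $X_1$ is $C\varepsilon$-light.

Where $|\theta-f|>4\varepsilon$, (23) gives $|\theta-f|\le2|\theta-\theta_i|$ for some $i$ with $x\in\mathcal B_2(z_i)$. By (18) and (19),
$$\int h^{-1}d\|X_2\|\le C\sum_ir_i^{-1}\int_{\Sigma\cap\mathcal B_5(z_i)}|\theta-\theta_i|\,d\mathcal H^n\le C\,\mathbf M(\partial X).\qquad∎$$

## 7. Proof of Theorem D

Take $\eta$ from Lemma 6. Let $\varepsilon>0$ be a small constant, fixed below, and take $\delta$ from Lemma 5. Define
$$W_1=W\llcorner\{h>t_1\},\qquad W_2=W_1\llcorner\{\Theta>t_2\},\qquad W_3=W_2\llcorner\{\beta<t_3\},$$
where $t_1\in(h_0,2h_0)$, $t_2\in(\varepsilon,2\varepsilon)$ and $t_3\in(\delta/2,\delta)$.

By the coarea formula, (4) and Lemma 4, the average masses of the three slices are at most, respectively,
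$$\frac{\mu\{h\le2h_0\}}{h_0}\le Ca,\qquad \frac1\varepsilon\int_{h\ge h_0}|(\nabla\Theta)^\top|\,d\mu\le\frac{Ca}\varepsilon,\qquad \frac C\delta\int_{\substack{h\ge h_0\\ \beta\ge\delta/2}}\frac{d\mu}h\le\frac{Ca}{\delta^2}.$$
The set $\operatorname{spt}W\cap\{h\ge h_0\}$ has finite $\mathcal H^n$ measure, so almost all these slices are thin. We can therefore choose $t_1,t_2,t_3$ in turn so that $\partial W_3$ is thin and
$$\mathbf M(\partial W_3)\le C(\varepsilon^{-1}+\delta^{-2}+1)\,a.\tag{24}$$

The chain $W_1-W_2$ is $C\varepsilon$-light. Indeed, the part of $\{h>t_1,\ \Theta\le t_2\}$ in a Whitney cube is covered by boundedly many balls $B(x,h(x)/16)$ centred in that part. Each such ball has measure at most $2\varepsilon h(x)^n$.

For the other two discarded pieces, (4) and (12) give
$$\int h^{-1}d\|W-W_1\|\le Ca,\qquad \int h^{-1}d\|W_2-W_3\|\le Ca/\delta.\tag{25}$$

The chain $W_3$ is supported in the compact set $F_0$ of Lemma 5. Put $X=p_\#W_3$, so that $\mathbf M(\partial X)\le C\,\mathbf M(\partial W_3)$. Apply the straight homotopy from $p$ to the identity to the cycle $\partial W_3$. Since $p$ is locally $2$-Lipschitz and moves each $x\in F_0$ by at most $h(x)/10$, this gives a thin chain $H$ in $\{h>1\}$ with
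$$\partial W_3=\partial X+\partial H,\qquad \int h^{-1}d\|H\|\le C\,\mathbf M(\partial W_3).\tag{26}$$

Apply Lemma 6 with $F=p(F_0)$ to write $X=q\tilde X+X_1+X_2$. Then
$$A=\partial W=q(\partial\tilde X)+\partial(Y_1+Y_2),$$
where
$$Y_1=(W_1-W_2)+X_1,\qquad Y_2=(W-W_1)+(W_2-W_3)+H+X_2.$$
The chains $\partial\tilde X$, $Y_1$ and $Y_2$ are thin and supported in $\{h\ge1\}$.

The chain $Y_1$ is $C\varepsilon$-light, with $C$ independent of $\varepsilon$ and $\delta$. Fix $\varepsilon$ so that $C\varepsilon\le\varepsilon_0$. Both $\varepsilon$ and $\delta$ now depend only on $N$ and $\kappa$. By (24)–(26) and Lemma 6,
$$\mathbf M(\partial\tilde X)+\int h^{-1}d\|Y_2\|\le Ca.$$
Lemma 1 completes the proof. ∎

## 8. Filling volumes and flat norms

**Proof of Theorem C.** Let $T=\partial R_0=\partial A_0$, where $R_0$ is a rectifiable $\Lambda$-current and $A_0$ is an $E$-valued current of finite mass. Fix $\varepsilon>0$.

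Apply polyhedral approximation and the deformation theorem [F1, §4.2] to the components of $R_0$ in a basis of $\Lambda$. This gives
$$R_0=L+R_1+\partial R_2,\qquad \mathbf M(R_1)<\varepsilon,$$
where $R_1,R_2$ are rectifiable $\Lambda$-currents and $L$ is a cellular $\Lambda$-chain in a sufficiently fine cubical grid. Constants depending on $E$ are harmless here, because the error can be made arbitrarily small. Note that $\partial(A_0-R_1)=\partial L$.

We next discretize $A_0-R_1$ with a constant independent of $E$. Use coordinates in which the grid has unit mesh. Choose a smooth function $s$ equal to $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. On the line, assign the function $s(t-j+1)-s(t-j)$ to the vertex $j$, and the form $s'(t-j)\,dt$ to the edge $[j,j+1]$.

Taking products gives a form $\omega_\sigma$ for each cell $\sigma$ of the grid. These forms are uniformly bounded, and their supports have bounded overlap. They satisfy $\int_\tau\omega_\sigma=\delta_{\sigma\tau}$, and exterior differentiation of them corresponds to the cellular coboundary. Hence
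$$S\longmapsto\sum_\sigma S(\omega_\sigma)\,\sigma$$
is a chain map that fixes cellular chains and increases mass by at most a factor $C_N$. Applying it to $A_0-R_1$ gives a cellular $E$-chain $A_1$ with
$$\partial A_1=\partial L,\qquad \mathbf M(A_1)\le C_N(\mathbf M(A_0)+\varepsilon).$$

Write $A_1=L+\partial B$ with $B$ cellular, and approximate the finitely many coefficients of $B$ by elements of $\mathbb Q\Lambda$. For some $\nu$ we obtain a cellular chain $A_2$ over $\nu^{-1}\Lambda$ with $\partial A_2=\partial L$ and $\mathbf M(A_2)\le\mathbf M(A_1)+\varepsilon$.

The chain $qA_2$ is a cycle, because $\partial L$ has coefficients in $\Lambda$. Theorem D, which is invariant under scaling, gives a cycle $\tilde A$ with $q\tilde A=qA_2$ and $\mathbf M(\tilde A)\le C\,\mathbf M(A_2)$. Then
$$R=A_2-\tilde A+R_1$$
is a rectifiable $\Lambda$-current with $\partial R=T$ and $\mathbf M(R)\le C(\mathbf M(A_0)+\varepsilon)$. Letting $\varepsilon\to0$ and minimizing over $A_0$ proves the first assertion.

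The lattice $\mathbb Z^k$ is $\frac12$-round in the $\ell^\infty$ norm for every $k$. The case $k=1$ is **Theorem A**.

To prove (1), write $\mathbf M_p$ for mass with respect to $\ell^p$. The inequalities $\mathbf M_\infty\le\mathbf M_p\le k^{1/p}\mathbf M_\infty$ give the factor $C_Nk^{1/p}$. Applying Theorem A to each component, and using $\mathbf M_p(S)\le\sum_i\mathbf M(S_i)\le k^{1-1/p}\mathbf M_p(S)$, gives the factor $C_Nk^{1-1/p}$. ∎

**Proof of Corollary B.** Part 1 follows from Theorem A and $\mathrm{FV}_{\mathbb R}(T)\le\mathrm{FV}_{\mathbb Z}(\nu T)/\nu$.

In part 2, the inequality $\mathbf F\le\mathcal F$ is immediate. Integral polyhedral chains are $\mathcal F$-dense, so we may assume that $S$ is polyhedral. Suppose $S=A+\partial B$ with real currents $A,B$ of finite mass. In $\mathbb R\times\mathbb R^N$, the integral boundary $T=\partial([0,1]\times S)$ has the real filling
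$$[0,1]\times A+\{1\}\times B-\{0\}\times B.$$
By Theorem A, it has an integral filling $R$ with $\mathbf M(R)\le C(\mathbf M(A)+\mathbf M(B))$.

Let $t$ be the first coordinate. Choose $s\in(0,1)$ so that the slice
$$R_s=\partial(R\llcorner\{t<s\})-T\llcorner\{t<s\}$$
is integer rectifiable, with $\mathbf M(R_s)\le\mathbf M(R)$. The projection $\pi$ to $\mathbb R^N$ sends $T\llcorner\{t<s\}$ to $-S$. Therefore
$$S=\pi_\#R_s-\partial\,\pi_\#(R\llcorner\{t<s\}),$$
and $\mathcal F(S)\le2\,\mathbf M(R)$. Taking the infimum over $A$ and $B$ finishes the proof. ∎
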